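% Claude. Autonomous unpublished manuscript
\input amstex
\documentstyle{amsppt}
\pagewidth{6.5truein}
\pageheight{9.0truein}
\NoBlackBoxes

\def\cee{{\Bbb C}}
\def\real{{\Bbb R}}
\def\que{{\Bbb Q}}
\def\zed{{\Bbb Z}}
\def\cp{{\Bbb C}{\Bbb P}}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}
\def\ep{\varepsilon}
\def\dbar{\bar\partial}
\def\tB{\widetilde B}
\def\tC{\widetilde C}
\def\tomega{\widetilde\omega}

\topmatter
\title On symplectically aspherical manifolds with prescribed fundamental group\endtitle
\abstract We show that a finitely presented group $G$ is the fundamental group of a closed symplectically aspherical manifold of dimension $2n\ge4$ if and only if some class in $H^2(G;\real)$ has nonzero $n$th power. For every such group, the spherical classes can be made to span an arbitrarily large subspace of 2-homology, on which the first Chern class may be chosen to vanish or not. These results follow from a general existence theorem, which produces closed symplectic manifolds with prescribed homotopy type below the middle dimension and prescribed rational symplectic class.
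\endabstract
\endtopmatter

\document

A closed symplectic manifold $(X,\omega)$ is {\it symplectically aspherical\/} if $[\omega]$ vanishes on the subspace $\Pi(X)\subset H_2(X;\real)$ spanned by spherical classes. This condition, together with the vanishing of $c_1(\omega)$ on $\Pi(X)$, was the setting of Floer's first work on the Arnol'd Conjecture. Gompf \cite{Go2} constructed 4-manifolds satisfying both conditions with $\Pi(X)$ arbitrarily large, proved that the two conditions are independent, and raised the question of which topologies, in particular which fundamental groups, can occur. Without asphericity, every finitely presented group occurs \cite{Go1}. With it there is an evident restriction: $[\omega]$ is pulled back from a class $a\in H^2(\pi_1(X);\real)$, and $a^n\ne0$ if $\dim X=2n$. Various families of groups have been realized by Ib\'a\~nez, K\c edra, Rudyak and Tralle \cite{IKRT}, and the abelian case was settled in \cite{KRT1}. The general problem is Question~6.1 of the survey \cite{KRT2}; see \cite{DDJ} for recent work in the K\"ahler case.

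We solve this problem by showing that the evident restriction is the only one, in every dimension $2n\ge4$ (Theorem~5). Moreover, Gompf's examples with large $\Pi(X)$, and his independence theorem, have counterparts for every group that occurs (Theorems~5 and~7). All of this follows from Theorem~4. There we start with a finite connected complex $K$ and classes $a\in H^2(K;\zed)$ and $A\in H_{2n}(K;\que)$ satisfying $\langle a^n,A\rangle>0$. We construct a closed symplectic $2n$-manifold $(X,\omega)$ and an $n$-connected map $f:X\to K$ such that $[\omega]=f^*a$ and $f_*[X]$ is a positive multiple of $A$. (A map is {\it $\ell$-connected\/} if it is bijective on $\pi_i$ for $i<\ell$ and surjective on $\pi_\ell$.)

The proof is by induction on $n$. A symplectic manifold of dimension $2n-2$ serves as a divisor, and a theorem of Eliashberg and Murphy \cite{EM} fills in its complement, except for some holes bounded by overtwisted spheres. These holes cannot be filled symplectically. They could be cut out and replaced by balls if certain Legendrian spheres on their boundaries bounded embedded Lagrangian disks, but the $h$-principle only supplies immersed disks. Our main observation is that the double points can be separated in a 2-fold branched covering, provided that we use different disks for the two copies of each hole. We begin with this step.

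We call the boundary $Y$ of a symplectic manifold {\it concave\/} if it has a collar $Y\times[1,1+\delta]$ on which $\omega=d(\rho\alpha)$. Here $\alpha$ is a contact form on $Y=\{\rho=1\}$. A Lagrangian immersion is {\it cylindrical\/} if it meets some such collar in the product of the interval with an embedded Legendrian submanifold. Exponents on line bundles denote tensor powers.

\proclaim{Lemma 1}
Let $(C,\omega)$ be a compact, connected symplectic manifold of dimension $2n\ge4$, whose boundary $Y$ is a concave union of spheres. Let $F\to C$ be a complex line bundle with $c_1(F)=[\omega]\in H^2(C;\real)$. Let $L=L^+\sqcup L^-$ be a finite disjoint union of $n$-disks, and let $\iota:(L,\partial L)\to(C,Y)$ be a cylindrical Lagrangian immersion whose only multiple points are transverse double points. Then for all large $m$ there is a 2-fold covering $\pi:\tC\to C$, branched along a closed submanifold $B$ disjoint from $Y\cup\iota(L)$, and a symplectic form $\tomega$ on $\tC$, with the following properties.
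\roster
\item"(i)" $[\tomega]=\pi^*[\omega]$, and $\tomega=\pi^*\omega$ near $\pi^{-1}(Y\cup\iota(L))$.
\item"(ii)" $\partial\tC$ consists of two copies $Y^\pm$ of $Y$, and $\iota$ lifts to an embedding of $L$ that sends $\partial L^\pm$ into $Y^\pm$.
\item"(iii)" There is a stable complex isomorphism $T\tC\cong\pi^*(TC+F^m-F^{2m})$. Along $\partial\tC$ it is homotopic to the one determined by $d\pi$ and a trivialization of $F|Y$.
\item"(iv)" $\pi$ is $n$-connected.
\endroster
\endproclaim

\demo{Proof}
Rescale $\omega$ so that $F$ has a unitary connection with curvature $-i\omega$. Fix a collar $Y\times[1,1+3\delta]$ on which $\iota$ is cylindrical, and write $\lambda=\rho\alpha$ and $\xi=\ker\alpha\subset TY$. Prolong the collar and the cylinders slightly past $\rho=1$, so that $C$ lies in an open manifold $C'$. Since $Y$ is a union of spheres of dimension at least 3, $F$ has a unit section $\sigma$ over the collar with $\nabla\sigma=-i\lambda\sigma$. Choose a compatible almost-complex structure $J$ with $\lambda=-d\rho\circ J$ on the collar. Near each double point, require $J$ to be standard in a Darboux chart in which the two branches are $\real^n$ and $i\real^n$. Let $g$ be the associated metric, and put $k=2m$. Derivatives of sections of $F^k$ will be measured in the metric $kg$, and all estimates will be uniform in $k$.

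A sequence of sections $s$ of $F^k$ is {\it asymptotically holomorphic\/} if $s$, $\nabla s$ and $\nabla^2s$ are $O(1)$, while $\dbar s$ and $\nabla\dbar s$ are $O(k^{-1/2})$. We use Mohsen's relative form of the transversality theorem of Donaldson \cite{D} and Auroux \cite{A} (\cite{M}, main theorem and Section~2.2). {\it Let $Q$ be a compact submanifold of a prequantized almost-K\"ahler manifold, the latter not necessarily compact. To any asymptotically holomorphic sequence one can add another, of arbitrarily small $C^2$-norm, so that the sum $s$ satisfies $|s|+|(\nabla s)|_{TQ}|\ge\eta$ on $Q$, for some $\eta>0$ and all large $k$. If $Q$ is a real hypersurface, $TQ$ can be replaced by $TQ\cap JTQ$.} We will apply this with $Q=C$, among others. (To reduce that case to one with $Q$ closed, take a closed $2n$-dimensional submanifold of $C'\times\cee$ containing $C\times0$, multiply the sections by the Gaussian section on $\cee$, and restrict the resulting perturbation to $C'\times0$.)

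We first construct a section concentrated along $\iota(L)$. The bundle $\iota^*F$ is flat, and $\sigma$ is parallel along the cylinders. Each component of $L$ is a disk with connected boundary, so $\sigma$ extends to a parallel unit section $p$ of $\iota^*F$. For the $j$th double point, choose a bump function $b_j$ on $L$ that is supported off the collar, equals 1 near one preimage of that point, and vanishes near all other preimages of double points. Set
$$u=\pm\exp\Bigl(i\sum t_jb_j\Bigr)p^m\qquad\text{on }L^\pm .$$
Choose $t_j\in[0,2\pi)$, depending on $m$, so that $u$ takes {\it opposite\/} values at the two preimages of each double point. Then $u^2$ descends to a unit section of $F^k$ over $\iota(L)$, equal to $\sigma^k$ on the collar.

The exponential map of $g$ immerses a thin normal disk bundle of $L$ in $C'$. Extend $u^2$ over this bundle by parallel transport along the normal geodesics. Multiply by $\exp(-k|y|_g^2/2)$, where $y$ is the normal vector, and by a fixed cutoff function equal to 1 near the part of the zero section lying over $C$. Summing over preimages gives a section $s_L$ on $C'$. In the transported frame the connection form is $-ik\lambda_L$ plus a term whose $g$-derivatives are all bounded, and $\lambda_L=\omega(y,\cdot)+O(|y|_g^2)$. Since $g(y,\cdot)+i\omega(y,\cdot)$ is complex linear, the $(0,1)$-part of $d(|y|_g^2/2)+i\lambda_L$ is $O(|y|_g^2)$. The functions $(k|y|_g^2)^{j/2}\exp(-k|y|_g^2/2)$ are bounded, so differentiating shows that $s_L$ is asymptotically holomorphic (cf\. \cite{AGM}). On $\iota(L)$, the section $s_L$ is $u^2$ times a real number $\ge1$. Indeed, the only extra terms occur near the double points. There the contribution of one branch reaches the other by parallel transport along the latter, on which $u^2$ is parallel.

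Now apply the transversality theorem to $s_L$, first with $Q=C$ and then, using a smaller perturbation, with $Q=Y_0=\{\rho=1+\delta\}$. We obtain an asymptotically holomorphic $s_1$ with $|s_1-s_L|\le\frac12$ and
$$|s_1|+|\nabla s_1|\ge\eta\ \text{ on }C,\qquad |s_1|+|(\nabla s_1)|_\xi|\ge\eta\ \text{ on }Y_0.\tag1$$
To keep the zero locus away from $Y$, set
$$s=s_0+s_1,\qquad s_0=h(\rho)\exp\bigl(-k(\rho-1-\delta)\bigr)\sigma^k,$$
where $h\ge0$ equals 1 for $\rho\le1+2\delta$ and 0 near $\rho=1+3\delta$. For $\rho\ge1+2\delta$, the section $s_0$ and its derivatives are exponentially small. Elsewhere on the collar, $\nabla s_0=-k(d\rho+i\lambda)s_0$. This form is complex linear, vanishes on $\xi$, and has norm comparable to $k^{1/2}|s_0|$. We claim that for large $k$,
$$|\dbar s|+|\nabla\dbar s|=O(k^{-1/2})\qquad\text{and}\qquad|s|+|\nabla s|\ge\eta/2\qquad\text{on }C.\tag2$$
The first estimate is now clear. For the second, fix a large constant $R$ and distinguish three regions. Where $|s_0|\ge Rk^{-1/2}$, the term $\nabla s_0$ dominates the bounded term $\nabla s_1$. Where $|s_0|\le k^{-1}$, both $s_0$ and $\nabla s_0$ are $O(k^{-1/2})$, and we use the first inequality of (1). At the remaining points $|\rho-1-\delta|\le k^{-1}\log k$, so the $kg$-distance to $Y_0$ tends to 0. By the bound on $\nabla^2s_1$, the second inequality of (1) holds at these points up to an error $o(1)$. Adding $s_0$ changes the value of the section by $o(1)$ and does not change its derivative along $\xi$. This proves (2).

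It follows that $s$ is transverse to 0 and that $B=s^{-1}(0)$ is symplectic. Define
$$\tC=\{v\in F^m\mid v^2=s\},$$
with $\pi$ the bundle projection, and let $\tB=\pi^{-1}(B)$. The function $s/\sigma^k$ has positive real part on $Y$. Hence $B$ misses $Y$, and $\partial\tC$ splits into two copies $Y^\pm$ according to the sign of $\Re(v/\sigma^m)$. Likewise, $s/u^2$ has positive real part on $\iota(L)$, so $B$ misses $\iota(L)$. Using the principal square root, we obtain a lift $v=u\sqrt{s/u^2}$ of $\iota$. It takes opposite nonzero values at the two preimages of each double point, so it is an embedding. It sends $\partial L^\pm$ into $Y^\pm$, and (ii) follows.

The symplectic form is the usual one on a branched cover (cf\. \cite{Go2}, Lemma~1). Let $\beta$ be any 2-form on $\tC$ that is positive on the planes $\ker d\pi=F^m$ along $\tB$. Then $\pi^*\omega+\ep\beta$ is nondegenerate for small $\ep>0$. Indeed, $(\pi^*\omega)^n$ is positive off $\tB$ and zero on it, while $(\pi^*\omega)^{n-1}\wedge\beta$ is positive near $\tB$. To define $\tomega$, take $\beta$ to be the differential of $|v|^2$ times the angular connection form, cut off near $\tB$ before differentiating. This gives (i).

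The connection identifies $T\tC$ with the kernel of the surjection
$$\pi^*(TC\oplus F^m)\to\pi^*F^{2m},\qquad(w,v')\mapsto2vv'-\nabla_ws.$$
Equip the domain with the direct sum of $\omega$ and $\ep$ times the fiber area form. The restriction of this form to $T\tC$ is $\pi^*\omega+\ep\beta'$, with $\beta'$ positive on $\ker d\pi$. For small $\ep$ it is therefore linearly homotopic to $\tomega$ through nondegenerate forms. The symplectic complement of $T\tC$ maps isomorphically to $\pi^*F^{2m}$. Off $\tB$, this complement tends to the summand $F^m$ as $\ep\to0$, and there the map is multiplication by $2v$. Thus the isomorphism preserves orientation and has the stated behavior on $\partial\tC$, proving (iii).

For (iv) we follow Donaldson's proof of the Lefschetz theorem. On $C-B$, let $\gamma=\nabla s/s$ and $\psi=\log|s|$, so that $d\psi=\Re\gamma$ and $d\gamma=-ik\omega$. Then
$$d(d\psi\circ J)=k\omega+2\,d\Im(\dbar s/s).$$
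At a critical point of $\psi$ we have $|\partial s|=|\dbar s|$. By (2), $\nabla s=O(k^{-1/2})$ and $|s|\ge\eta/3$ there, so the last term above is $O(k^{-1/2})$. Hence the Hessian of $\psi$ has negative trace on every complex line, and has index at least $n$. This persists when we perturb $\psi$ to a Morse function. Also, $\psi$ increases in the outward direction along $Y$. Thus $C$ is obtained from a tubular neighborhood of $B$ by attaching handles of index $\ge n$, and $\tC$ is obtained from a tubular neighborhood of $\tB$ by attaching both lifts of each handle. Up to homotopy, both spaces are built from $B$ using cells of dimension $\ge n$, and each $n$-cell of $C$ occurs twice in $\tC$ with the same attaching map. This implies (iv).\qed
\enddemo

\example{Example 2 -- An overtwisted sphere}
We next describe the holes to which Lemma~1 will be applied. Fix $n\ge2$, let $P$ be the unit disk bundle of $T^*S^{n-1}$, and let $\tau$ be its Dehn twist. We use the standard facts about contact open books with page $P$ (see \cite{vK}). Monodromy $\tau$ gives the standard contact sphere $\Sigma_0$, and trivial monodromy gives $\partial(P\times D^2)\approx S^{n-1}\times S^n$. The zero section of any page is Legendrian, and attaching a Weinstein handle along it composes the monodromy with $\tau$. Monodromy $\tau^{-1}$ gives a contact manifold $\Sigma$ diffeomorphic to $S^{2n-1}$. It is a negative stabilization, so it is overtwisted \cite{CMP}.

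Let $\Lambda_1,\ldots,\Lambda_4\subset\Sigma$ be the zero sections of four consecutive nearby pages. The links $\Lambda_1\cup\Lambda_2$ and $\Lambda_3\cup\Lambda_4$ are Legendrian isotopic. Attaching handles along either one gives a Weinstein cobordism $V$ from $\Sigma$ to $\Sigma_0$. Let $Z$ be the closed $(n-1)$-connected manifold obtained by capping $V$ with two balls. We need three properties of $V$.

(a) {\it The complex bundle $TV$ has a trivialization $\varphi$ that agrees along $\Sigma_0$ with the standard trivialization of $T\cee^n$. Any stable complex trivialization of $TV$ that is homotopic to $\varphi$ on $\Sigma$ is also homotopic to $\varphi$ on $\Sigma_0$.}

The bundle is trivial over $\Sigma$, since $\pi_{2n-2}(U(n))=0$. The two handles give equal obstructions in $\pi_{n-1}(U(n))$, and this group vanishes for $n$ odd. For $n$ even it is $\zed$, and the obstruction is detected by $c_{n/2}(V_1)$, where $V_1$ is the cobordism given by the first handle. The top of $V_1$ is $Y_1=\partial(P\times D^2)$. Since $H^{n+1}(V_1,Y_1)=0$, the restriction $\zed\cong H^n(V_1)\to H^n(Y_1)\cong\zed$ is onto, and hence is an isomorphism. But $P\times D^2$ has trivial complex tangent bundle, so $c_{n/2}(V_1)=0$. Thus $TV$ is trivial. Up to homotopy, $V$ is the wedge of $\Sigma_0$ with two $n$-spheres, so it retracts to $\Sigma_0$, and we can adjust the trivialization to be standard there. The last assertion holds because $\Sigma$ and $\Sigma_0$ are homologous in $V$, and $\pi_{2n-1}(U)$ injects into $H_{2n-1}(U)$.

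(b) {\it In any collar $\Sigma\times[1,1+\delta]$ of the symplectization, the spheres $\Lambda_i\times1$ bound four disks forming a cylindrical Lagrangian immersion with only transverse double points.}

By (a), the Gauss map of the cylinder over $\Lambda_i$, computed with $\varphi$, is nullhomotopic: it extends over the core of the handle. Also, $\Lambda_i$ is nullhomotopic in $\Sigma$. Thus the germ of the cylinder extends to a formal Lagrangian immersion of a disk into the collar. Since $\rho\alpha$ vanishes on the cylinder, this lifts to a formal Legendrian immersion into the contactization of the collar, which is genuine near the boundary. Gromov's $h$-principle \cite{Gr} says that such a formal Legendrian immersion can be deformed to a genuine one, relative to a neighborhood of the boundary. Project back to the collar and put the disks in general position.

For the third property, suppose that $M$ is a closed oriented $2n$-manifold, and that an isomorphism of $TM$ with an oriented bundle $\Theta$ is given outside a ball. The obstruction to extending it lies in $\pi_{2n-1}(SO(2n))$. We choose its sign so that its Euler number is $\chi(M)-\langle e(\Theta),[M]\rangle$. Recall that the stably trivial elements of this group form an infinite cyclic subgroup, generated by the class $t$ of $TS^{2n}$, which has Euler number 2.

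(c) {\it The obstruction $o$ to extending $\varphi$ over the ball capping $\Sigma$ satisfies $2o=2(-1)^nt$. If $n$ is even, then $o=t$.}

Since $\varphi$ is standard on $\Sigma_0$, it parallelizes $T^{2n}\#Z$ outside that ball. Hence $o$ has Euler number $\chi(T^{2n}\#Z)=2(-1)^n$. It remains to examine its image in $\pi_{2n-1}(SO)$. For $n$ odd, this group has order at most 2. For $n$ even it is $\zed$, and the image is detected by the top Pontryagin number of $Z$, which is a nonzero multiple of the signature. The intersection form of $Z$ is unimodular of rank 2. We saw in (a) that the class of the first handle is carried by the hypersurface $Y_1$, so it has square 0. The signature therefore vanishes.
\endexample

From now on, $K$ is a finite connected complex and $E\to K$ is a Hermitian line bundle with $c_1(E)=a$. We write $\Delta(E)$ and $S(E)$ for its disk and circle bundles. Given a stable complex vector bundle $\zeta$ over $K$, a {\it $\zeta$-manifold\/} is a compact manifold $M$ with a map $f:M\to K$ and a stable real isomorphism $TM\cong f^*\zeta$. A {\it symplectic $\zeta$-manifold\/} is a closed $\zeta$-manifold with a symplectic form $\omega$ such that $[\omega]=f^*a\in H^2(M;\real)$ and the isomorphism is complex linear up to homotopy. The zero locus of a transverse section of $f^*E^j$ over a $\zeta$-manifold is naturally a $(\zeta-E^j)$-manifold. The next theorem is the inductive step.

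\proclaim{Theorem 3}
Let $M$ be a closed $\zeta$-manifold of dimension $2n\ge4$, and let $D\ne\emptyset$ be the zero locus of a transverse section of $f^*E^j$, with $j\ge1$. Suppose that $D$ has a form $\omega_D$ making it a symplectic $(\zeta-E^j)$-manifold, and that $f|D$ is $\ell$-connected, with $\ell\ge0$. Then for some $m$ there is a connected symplectic $(\zeta+E^m-E^{2m})$-manifold $X$ of dimension $2n$, whose map to $K$ is $\min(n,\ell+2)$-connected and sends $[X]$ to $2f_*[M]$.
\endproclaim

\demo{Proof}
Write $M=N\cup W$, where $N$ is a closed tubular neighborhood of $D$ and $W$ is the closure of its complement. The section lifts $f$ to a map $(M,W)\to(\Delta(E^j),S(E^j))$. The stable tangent bundle of $W$ is pulled back from $S(E^j)$. Hence we can make $W\to S(E^j)$ $n$-connected by surgeries on the interior of $W$ (\cite{W}, Theorem~1.2), retaining the $\zeta$-structure and the class $f_*[M]$. In particular, $W$ is now connected. The groups $\pi_1(M)$ and $\pi_1(K)$ are obtained from $\pi_1(W)\cong\pi_1(S(E^j))$ by killing the circle fiber, so $f$ is an isomorphism on $\pi_1$. Now use homology with coefficients in $\zed[\pi_1(K)]$. The Thom isomorphism identifies $H_i(M,W)\to H_i(\Delta(E^j),S(E^j))$ with $H_{i-2}(D)\to H_{i-2}(K)$. The five lemma and the relative Hurewicz theorem then show that $f$ is $\min(n,\ell+2)$-connected. Below we will sum $M$ with $(n-1)$-connected manifolds on which $f$ is constant. This affects neither the connectivity just obtained nor $f_*[M]$.

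Identify $N$ with the unit disk bundle $\{|z|\le1\}$ of $f^*E^j|D$. Since $[\omega_D]=f^*a$, a multiple $\alpha$ of a connection form satisfies $d\alpha=\omega_D$ and has integral $-1/j$ over each fiber circle. The form $d\bigl((1-|z|^2/2)\alpha\bigr)$ extends across $D$ to a symplectic form on $N$ with concave boundary. By hypothesis, the isomorphism $TN\cong f^*\zeta$ is complex linear up to homotopy.

If $n=2$, we enlarge $N$ to make one boundary component $Y'$ overtwisted. Attaching handles along $\Lambda_1\cup\Lambda_2$ gives a Weinstein cobordism from $Y'\#\Sigma$ to $Y'\#\Sigma_0=Y'$, diffeomorphic to $(Y'\times I)\#Z$. Rescale it and glue it to $N$. The trivialization $\varphi$ extends the stable complex isomorphism $TN\cong f^*\zeta$ over this cobordism. Since $o=t$ is stably trivial, the result still agrees with the $\zeta$-structure of $W$ along the new boundary $Y'\#\Sigma\approx Y'$. Thus we have merely replaced $M$ by $M\#Z$.

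Next we construct an almost-complex structure on $W$ minus some balls. Since $U/U(n)$ is $2n$-connected, $TN$ extends to a complex $n$-plane bundle $\Theta$ over $M$ stably isomorphic to $f^*\zeta$. Since $SO/SO(2n)$ is $(2n-1)$-connected, the $\zeta$-structure comes from an isomorphism $TM\cong\Theta$ defined outside a ball in $W$ and equal to the identity over $N$. The obstruction to extending it is stably trivial, say $d\cdot t$. Summing $W$ with a stably framed $S^n\times S^n$ adds $(-1)^nt$ to the obstruction. Choose an even $r>0$ and an integer $q\ge0$ with $d+(-1)^nq=(-1)^nr$. After $q$ such sums the obstruction equals $r\cdot o$, by Example~2(c). We can therefore distribute it among $r$ balls, with obstruction $o$ on each. Deleting these balls from $W$ leaves an almost-complex cobordism $W_0$ from $r$ copies of $\Sigma$ to $\partial N$. We can assume that $f$ is constant on a collar $U$ of these spheres. The stable complex isomorphism $TW_0\cong f^*\zeta$ restricts to $\varphi$ on each of them.

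We now invoke Theorem~1.1 of \cite{EM}. {\it Let a connected almost-symplectic cobordism of dimension $2n\ge4$ between nonempty contact manifolds be given. Suppose that some component of the negative boundary is overtwisted, and, if $n=2$, that some component of the positive boundary is too. Then the almost-symplectic structure is homotopic rel boundary to a Liouville cobordism structure.} Apply this to $W_0$, scale down the Liouville form, and glue $W_0$ to $N$ using a piece of the symplectization of $\partial N$. We obtain a symplectic manifold $(C,\omega)$ whose boundary consists of $r$ concave copies of $\Sigma$. On $C-D$, the form $\omega$ has a primitive whose integral over small meridians of $D$ tends to $-1/j$. By Stokes' Theorem, the area of any closed surface in $C$ is $1/j$ times its intersection number with $D$. Thus $[\omega]=f^*a$.

Choose disks in $U$ as in Example~2(b), four for each boundary sphere. Let $L^+$ consist of those bounded by copies of $\Lambda_1$ and $\Lambda_2$, and let $L^-$ consist of the others. Apply Lemma~1 with $F=f^*E$, and put $\zeta'=\zeta+E^m-E^{2m}$. The boundary of $\tC$ consists of $2r$ copies of $\Sigma$. In each one, either $\Lambda_1\cup\Lambda_2$ or $\Lambda_3\cup\Lambda_4$ bounds embedded Lagrangian disks. All of these disks are disjoint, and they lie in $\pi^{-1}(U)$.

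Prolong the negative ends of $\tC$ and $V$ by half-symplectizations. By the Lagrangian neighborhood theorem, each end of $\tC$ together with its two disks has a neighborhood symplectomorphic to a neighborhood of the end of $V$ together with the cores of its handles. The backward Liouville flow carries the prolonged $V$ into any such neighborhood. We thus find $2r$ disjoint rescaled copies of $V$ containing the ends of $\tC$, on each of which $f\circ\pi$ is constant. Their tops are standard contact spheres. Remove these copies of $V$, leaving a connected manifold $X_0$ with standard concave boundary. Fill the boundary with star-shaped domains in $\cee^n$ to obtain a closed symplectic manifold $X$. Extend $f\circ\pi|X_0$ by constants to a map $f':X\to K$.

We check the required properties. Since $H^2(X;\real)$ injects into $H^2(X_0;\real)$, Lemma~1(i) shows that the symplectic class is $(f')^*a$. Since $\pi$ has degree 2 and all of our modifications take place where the maps are constant, $f'_*[X]=2f_*[M]$. Lemma~1(iii) gives a stable complex isomorphism $T\tC\cong\pi^*f^*\zeta'$. On each copy of $V$ this is a stable trivialization that restricts to $\varphi$ on $\Sigma$. By Example~2(a) it is standard on $\Sigma_0$, so it extends over the new balls. Thus $X$ is a symplectic $\zeta'$-manifold. Finally, $f\circ\pi$ is $\min(n,\ell+2)$-connected by Lemma~1(iv). Up to homotopy, $\tC$ is the wedge of $X_0$ with $n$-spheres on which this map is constant. Hence $f'|X_0$ has the same connectivity, and so does $f'$.\qed
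\enddemo

\proclaim{Theorem 4}
Let $K$ be a finite connected complex, let $E\to K$ be a complex line bundle with $c_1(E)=a$, and let $\zeta_0$ be any stable complex vector bundle over $K$. Suppose that $n\ge1$ and that $A\in H_{2n}(K;\que)$ satisfies $\langle a^n,A\rangle>0$. Then there is a closed, connected symplectic $2n$-manifold $(X,\omega)$ with an $n$-connected map $f:X\to K$ such that
\roster
\item"(i)" $[\omega]=f^*a\in H^2(X;\real)$;
\item"(ii)" $f_*[X]$ is a positive multiple of $A$ in $H_{2n}(K;\que)$;
\item"(iii)" $TX$ is stably isomorphic, as a complex bundle, to $f^*(\zeta_0+p(E))$ for some polynomial $p$ with integer coefficients.
\endroster
\endproclaim

\demo{Proof}
We use induction on $n$. For $n=1$, rescale $A$ to be integral. Represent $2A$ by a map of a closed, connected surface $X$, and add handles to make the map surjective on $\pi_1$. By adding further handles on which $f$ is constant, we can arrange that $\chi(X)=2\langle c_1(\zeta_0)+ja,A\rangle$ for some very negative integer $j$. Stable complex bundles over $X$ are classified by degree, so (iii) holds with $p(E)=jE$. Since $\langle a,A\rangle>0$, the class $f^*a$ contains an area form.

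Now let $n\ge2$. The class $a\cap A$ pairs positively with $a^{n-1}$. By induction, a positive multiple of it is represented by a symplectic $\zeta_1$-manifold $D$, where $\zeta_1=\zeta_0+p_1(E)$. Put $\zeta=\zeta_1+E$, and let $N$ be the disk bundle of the pullback of $E$ to $D$. This is a $\zeta$-manifold, with a map $(N,\partial N)\to(\Delta(E),S(E))$.

The bordism groups of $\zeta$-manifolds over a space or pair mapping to $K$ are stable homotopy groups of a Thom spectrum. By Serre's finiteness theorem and the Thom isomorphism, the fundamental class identifies them rationally with ordinary homology. The composite
$$H_{2n}(K;\que)\to H_{2n}(\Delta(E),S(E);\que)\cong H_{2n-2}(K;\que)$$
is cap product with $a$, and $[N,\partial N]$ corresponds to the class of $D$. Hence there is a closed $\zeta$-manifold $M'$, representing a positive multiple of $A$, that is bordant over the pair $(\Delta(E),S(E))$ to a positive number of copies of $N$. The part of the boundary of this bordism that lies over $S(E)$ closes up the copies of $N$ to a $\zeta$-manifold $M$, bordant to $M'$ over $K$. The tautological section of the pullback of $E$ to $M$ vanishes transversely, exactly along the copies of $D$. Theorem~3, with $j=1$ and $\ell=0$, now gives a connected symplectic manifold $X$ satisfying (i)--(iii), with $f$ 2-connected.

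Suppose that we have such an $X$ with $f$ $\ell$-connected, where $\ell<n$. By Donaldson's theorem \cite{D}, for large $j$ the bundle $f^*E^j$ has a transverse section whose zero locus $D'$ is symplectic, with normal bundle $f^*E^j|D'$, and whose inclusion in $X$ is $(n-1)$-connected. Then $f|D'$ is $\ell$-connected. Applying Theorem~3 to $(X,D')$ raises the connectivity to $\min(n,\ell+2)$ and preserves (i)--(iii). After finitely many repetitions, $f$ is $n$-connected.\qed
\enddemo

\proclaim{Theorem 5}
Let $G$ be a finitely presented group, and let $n\ge2$. The following are equivalent.
\roster
\item"(i)" $G$ is the fundamental group of a closed symplectically aspherical $2n$-manifold.
\item"(ii)" There is a class $a\in H^2(G;\real)$ with $a^n\ne0$.
\item"(iii)" $G$ is the fundamental group of closed symplectic $2n$-manifolds $(X,\omega)$ with $\dim\Pi(X)$ arbitrarily large and $\omega|\Pi(X)=c_1(\omega)|\Pi(X)=0$.
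\endroster
Moreover, for $2\le\ell<n$, the group $G$ is the fundamental group of a closed symplectic $2n$-manifold with $\pi_2=\cdots=\pi_\ell=0$ if and only if {\rm(ii)} holds and $G$ has a classifying space with finite $(\ell+1)$-skeleton.
\endproclaim

\demo{Proof}
Clearly (iii) implies (i). If (i) holds, then Hopf's exact sequence $\pi_2(X)\to H_2(X)\to H_2(G)\to0$ shows that $[\omega]$ is pulled back from $H^2(G;\real)$. Since $[\omega]^n\ne0$, we obtain (ii).

Assume (ii), and choose $A\in H_{2n}(G;\que)$ with $\langle a^n,A\rangle>0$. Since $H_2(G)$ is finitely generated, we can perturb $a$ to be rational and then rescale it to be integral, preserving this inequality. Choose a classifying space $BG$ with finite 2-skeleton, and a finite subcomplex $K_0$ that contains this skeleton and carries $A$. Let $K$ be the wedge of $K_0$ with $b$ copies of $S^2$. Apply Theorem~4 with $\zeta_0=0$ and with $E$ pulled back from $BG$. Since $f$ is 2-connected, $\pi_1(X)\cong G$ and $\pi_2(X)$ maps onto $\pi_2(K)$. Thus $\dim\Pi(X)\ge b$. Both $[\omega]$ and $c_1(\omega)$ are multiples of the pullback of $a$ from $BG$, so they vanish on $\Pi(X)$. This proves (iii).

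For the last assertion, suppose that $BG$ has finite $(\ell+1)$-skeleton. Include this skeleton in $K_0$, and take $b=0$. Then $\pi_i(X)\cong\pi_i(K_0)=0$ for $2\le i\le\ell$. Conversely, a closed symplectic manifold with these homotopy groups trivial satisfies (i), and it can be made into a classifying space by attaching cells of dimension at least $\ell+2$.\qed
\enddemo

In particular, if no dimension is specified, a finitely presented group is the fundamental group of a closed symplectically aspherical manifold of positive dimension if and only if it is the group of a closed oriented surface of positive genus or has a real 2-dimensional class with nonzero square.

\example{Example 6 -- Some groups and manifolds}
If $G$ satisfies Theorem~5(ii), then so does every finitely presented group that retracts onto $G$. Thus $\zed^{2n}*H$ and $\zed^{2n}\times H$ occur in dimension $2n$, for every finitely presented $H$. If $\Gamma$ is the fundamental group of a fake projective plane, then $\Gamma*\zed$ gives a symplectically aspherical 4-manifold with $b_1=1$, the one value of $b_1$ left open in \cite{KRT2}. The fundamental group of any closed, oriented, aspherical 4-manifold with $b_2>0$ also occurs in dimension 4, since the intersection form is nondegenerate. This includes the real hyperbolic ones.

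When $n\ge3$ and $b\ge1$, none of the manifolds constructed for Theorem~5(iii) has the homotopy type of a K\"ahler manifold, whatever the group $G$. Indeed, $f^*$ is then an isomorphism on $H^2$. A class dual to one of the wedge summands $S^2$ has zero product with all of $H^2(X;\real)$, contrary to the Hard Lefschetz Theorem.

We can also take $K$ to be a closed, connected, oriented $2n$-manifold $M$ with an integral class $a$ satisfying $\langle a^n,[M]\rangle>0$. Theorem~4 then gives an $n$-connected map $X\to M$ of positive degree that pulls $a$ back to a symplectic class. For arbitrary $M$, taking $K=M\vee\cp^n$ and $A=[M]+[\cp^n]$ recovers the theorem of Fine and Panov \cite{FP} that $M$ is dominated by a symplectic manifold. Their construction uses twistor spaces of negatively curved manifolds, and its symplectic class comes from the twistor space rather than from $M$.
\endexample

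\proclaim{Theorem 7}
Let $G$ and $n$ satisfy the conditions of Theorem~5. Then the conditions $\omega|\Pi(X)=0$ and $c_1(\omega)|\Pi(X)=0$ are independent among closed symplectic $2n$-manifolds with fundamental group $G$.
\endproclaim

\demo{Proof}
Take $K=K_0\vee S^2$ and $E$ as in the proof of Theorem~5. With $\zeta_0=0$, both conditions hold and $\Pi(X)\ne0$. Now let $\zeta_0$ be a line bundle of degree 1 on the summand $S^2$. Since $f$ is surjective on $\pi_2$, some sphere in $X$ maps to the class of this summand. By Theorem~4(iii), $c_1(\omega)$ takes the value 1 on that sphere, while $\omega|\Pi(X)$ is still 0. In either example, we can add to $\omega$ a small closed form that is nonzero on $\Pi(X)$. This destroys the first condition without changing $c_1(\omega)$, and gives the remaining two cases.\qed
\enddemo

\example{Remark 8}
Several of the ideas above come from earlier work. Branched coverings were used to construct symplectically aspherical manifolds in \cite{Go2}, which also records Koll\'ar's observation that it suffices to pull the symplectic class back from a space with $\pi_2=0$. Eliashberg proposed branched coverings as a source of symplectic flexibility (\cite{E}, Conjecture~6.2). Eliashberg and Murphy \cite{EM} already combined their theorem with a closed symplectic manifold to obtain symplectic forms with an overtwisted conical singularity. Sections concentrated along an isotropic submanifold are due to Auroux, Gayet and Mohsen \cite{AGM}. Exponentials of plurisubharmonic functions, like our $s_0$, are used by Giroux \cite{Gi}, and Donaldson's construction in the presence of a contact boundary was studied by Presas \cite{P}. The new steps are the choice of phases that separates the double points in Lemma~1, its use to remove the singularities, and the induction on dimension.

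The connectivity in Theorem~4 is optimal. For $n\ge2$ and $K=\cp^n\vee S^{n+1}$, an $(n+1)$-connected map would force $b_{n+1}(X)>b_{n-1}(X)$. On the other hand, we have proved Theorem~4 only for integral classes $a$, and hence by rescaling for rational ones. We have not shown that every irrational class is realized exactly, although this makes no difference to Theorems~5 and~7. Also, the construction changes the underlying manifold, so it does not address the existence of symplectic forms on a prescribed manifold.
\endexample

\Refs
\widestnumber\key{KRT2}

\ref\key A\by D. Auroux\paper Asymptotically holomorphic families of symplectic submanifolds\jour Geom. Funct. Anal.\vol7\yr1997\pages971--995\endref

\ref\key AGM\by D. Auroux, D. Gayet and J.-P. Mohsen\paper Symplectic hypersurfaces in the complement of an isotropic submanifold\jour Math. Ann.\vol321\yr2001\pages739--754\endref

\ref\key CMP\by R. Casals, E. Murphy and F. Presas\paper Geometric criteria for overtwistedness\jour J. Amer. Math. Soc.\vol32\yr2019\pages563--604\endref

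\ref\key DDJ\by L. F. Di Cerbo, A. Dranishnikov and E. Jauhari\paper Symplectically aspherical K\"ahler manifolds, scalar curvature, and the fundamental group\paperinfo arXiv:2607.05170\endref

\ref\key D\by S. K. Donaldson\paper Symplectic submanifolds and almost-complex geometry\jour J. Differential Geom.\vol44\yr1996\pages666--705\endref

\ref\key E\by Y. Eliashberg\paper Recent advances in symplectic flexibility\jour Bull. Amer. Math. Soc.\vol52\yr2015\pages1--26\endref

\ref\key EM\by Y. Eliashberg and E. Murphy\paper Making cobordisms symplectic\jour J. Amer. Math. Soc.\vol36\yr2023\pages1--29\endref

\ref\key FP\by J. Fine and D. Panov\paper Symplectic domination\jour Bull. London Math. Soc.\vol53\yr2021\pages100--103\endref

\ref\key Gi\by E. Giroux\paper Remarks on Donaldson's symplectic submanifolds\jour Pure Appl. Math. Q.\vol13\yr2017\pages369--388\endref

\ref\key Go1\by R. E. Gompf\paper A new construction of symplectic manifolds\jour Ann. of Math.\vol142\yr1995\pages527--595\endref

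\ref\key Go2\bysame\paper On symplectically aspherical manifolds with nontrivial $\pi_2$\jour Math. Res. Lett.\vol5\yr1998\pages599--603\endref

\ref\key Gr\by M. Gromov\book Partial Differential Relations\publ Springer\yr1986\endref

\ref\key IKRT\by R. Ib\'a\~nez, J. K\c edra, Yu. Rudyak and A. Tralle\paper On fundamental groups of symplectically aspherical manifolds\jour Math. Z.\vol248\yr2004\pages805--826\endref

\ref\key KRT1\by J. K\c edra, Yu. Rudyak and A. Tralle\paper On fundamental groups of symplectically aspherical manifolds II: Abelian groups\jour Math. Z.\vol256\yr2007\pages825--835\endref

\ref\key KRT2\bysame\paper Symplectically aspherical manifolds\jour J. Fixed Point Theory Appl.\vol3\yr2008\pages1--21\endref

\ref\key vK\by O. van Koert\paper Lecture notes on stabilization of contact open books\jour M\"unster J. Math.\vol10\yr2017\pages425--455\endref

\ref\key M\by J.-P. Mohsen\paper Transversalit\'e quantitative en g\'eom\'etrie symplectique: sous-vari\'et\'es et hypersurfaces\jour Ann. Fac. Sci. Toulouse Math.\vol28\yr2019\finalinfo arXiv:1307.0837\endref

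\ref\key P\by F. Presas\paper Submanifolds of symplectic manifolds with contact border\paperinfo arXiv:math/0007037\endref

\ref\key W\by C. T. C. Wall\book Surgery on Compact Manifolds\bookinfo 2nd edition\publ Amer. Math. Soc.\yr1999\endref

\endRefs
\enddocument
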